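\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{enumerate,amsmath,amsthm,amssymb,etoolbox,hyperref}

\newtheoremstyle{block}{}{}{}{}{\bfseries}{}{\newline}{}
\newtheoremstyle{inline}{}{}{}{}{\bfseries}{}{3pt}{}
\theoremstyle{block}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\newtheorem{nota}[defi]{Notation}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:main}}
\newtheorem*{introB}{Theorem \ref{thm:transvections}}
\newtheorem*{introC}{Theorem \ref{thm:dehn}}
\theoremstyle{inline}
\newtheorem*{pf}{proof:}
\AtEndEnvironment{pf}{\qed}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CVr}{CV_n^{red}}
\DeclareMathOperator{\Aut}{Aut}
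\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tv}{Tv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Reduced Outer Space is not CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for $n\geq 4$ reduced Outer Space $\CVr$ carries no CAT(0) metric which is invariant under a finite index subgroup of $\Out(F_n)$. The metric is only required to induce the usual topology. It may be incomplete and need not respect the simplicial structure.

The proof has two parts. Free groups of transvections have almost fixed points in every action on a finite dimensional CAT(0) space. A cohomology class with coefficients in the Steinberg module shows that these almost fixed points cannot be arranged in the thin part of $\CVr$.

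We also show that for $n\geq4$ the symmetric Lipschitz metric on $\CVr$ has at least exponential Dehn function.
\end{abstract}

\tableofcontents

\section*{Introduction}
In 1986 Culler and Vogtmann \cite{CV86} constructed a contractible space of marked metric graphs without separating edges on which $\Out(F_n)$ acts properly. Today it is called reduced Outer Space $\CVr$, and $CV_n$ denotes the larger space in which separating edges are allowed. Its two classical models are non-positively curved. The symmetric space of $\GL(n,\Z)$ has a complete invariant CAT(0) metric, and Teichm\"uller space has the Weil--Petersson metric, which is CAT(0) but incomplete. The space $CV_2^{red}$ is equivariantly homeomorphic to the hyperbolic plane. So one asks whether Outer Space has an invariant CAT(0) metric in higher rank.

Bridson \cite{Br91} proved in 1991 that for $n\geq3$ the Culler--Vogtmann complex has no $\Out(F_n)$-invariant piecewise Euclidean or piecewise hyperbolic CAT(0) metric. The same class of metrics was studied for free products by Cunningham \cite{Cu19} and Lyman \cite{Ly22}. Gersten \cite{Ge94} showed that for $n\geq4$ the group $\Out(F_n)$ has no proper cocompact action on a CAT(0) space, which excludes all invariant CAT(0) metrics on the spine. By \cite{Br11} the Nielsen automorphisms even have fixed points in every semisimple action on a complete CAT(0) space if $n\geq4$.

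These results do not decide the question for general metrics on the space itself. The action is not cocompact, so Nielsen automorphisms can be parabolic, as elementary matrices are, or fix points of the completion, as Dehn twists do. Bridson and Vogtmann raise the problem for complete metrics in \cite[Section 2.3]{BV06} and suggest an approach by fixed point theorems. Complete invariant geodesic metrics were constructed by Ji \cite{Ji12}, and candidates for a Weil--Petersson metric were studied in \cite{PS14} and \cite{ACR23}. We settle the question for the space of \cite{CV86} in every rank $n\geq4$:

\begin{introA}
Let $n\geq4$. No CAT(0) metric on $\CVr$ which induces the usual topology is invariant under a finite index subgroup of $\Out(F_n)$.
\end{introA}

In particular no finite cover of $\CVr/\Out(F_n)$ given by a torsion free subgroup has a complete locally CAT(0) metric. The proof uses the absence of separating edges in an essential way. The question remains open for the unreduced space $CV_n$, which is the version defined in \cite{BV06}, and for $n=3$.

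The first step is to extend Gersten's argument from a single transvection to a free group of transvections.

\begin{introB}
Let $n\geq4$ and $F_n=A*B$, where $B$ has rank at least two, and fix a basis of $B$. In every isometric action of $\Aut(F_n)$ on a complete finite dimensional CAT(0) space, the group $\Tv(A)$ of automorphisms which fix $A$ and multiply the basis elements of $B$ on both sides by elements of $A$ has almost fixed points.
\end{introB}

Conjugating $B$ by an element of $A$ commutes in $\Out(F_n)$ with conjugating $A$ by an element of $B$. In a CAT(0) metric there would therefore be points which are almost fixed by both kinds of twists. One expects the first kind to move a graph very little only if $A$ is short, and the second only if $B$ is short. Without a separating edge $A$ and $B$ cannot both be short. For an arbitrary metric we cannot locate the almost fixed points this precisely, and we replace this picture by an obstruction in cohomology. For the Lipschitz metric of Francaviglia and Martino \cite{FM11} it can be used directly and gives:

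\begin{introC}
For $n\geq4$ the space $\CVr$ with the symmetric Lipschitz metric has at least exponential Dehn function. In particular it is not quasi-isometric to a CAT(0) space.
\end{introC}

\subsection*{Roadmap}
\textbf{Section 1} fixes the notation and states the results which we quote.

\textbf{Section 2} shows that transvections have almost fixed points.

\textbf{Section 3} arranges groups of twists in a cell complex and proves a vanishing theorem for its cohomology.

In \textbf{Section 4} we deduce that there is a non-zero obstruction to mapping this complex equivariantly to the Tits building of $\Q^n$.

\textbf{Section 5} shows that an invariant CAT(0) metric would make the obstruction vanish, which proves theorem \ref{thm:main}.

\textbf{Section 6} treats the Lipschitz metric and can be read directly after section 1. The appendix bounds the dimension of the completion of an incomplete metric.

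\section{Preliminaries}
We recall the spaces which occur in the proof. Our references for standard facts are \cite{BH99} for CAT(0) spaces and \cite{Bro82} for the cohomology of groups. All chain complexes and modules are over $\Q$.

\begin{defi}
A point of \emph{reduced Outer Space} $\CVr$ is a finite connected metric graph $X$ of total length $1$, with no separating edges and no vertices of valency less than $3$, together with an isomorphism $F_n\cong\pi_1(X)$ given up to conjugation. Marked graphs which differ by an isometry are identified. We write $l_X(w)$ for the length of the immersed loop which represents $w\in F_n$.
\end{defi}

Such a graph has at most $3n-3$ edges. Varying their lengths gives open simplices, and $\CVr$ is a locally finite polyhedron of dimension $3n-4$. The group $\Out(F_n)$ acts properly discontinuously by change of marking. For each $c>0$ it acts cocompactly on the set of graphs without circles shorter than $c$. We let $\Aut(F_n)$ act from the left via $\Out(F_n)$.

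\begin{nota}
Let $F_n=A*B$, with fixed bases of $A$ and $B$. We regard $\Aut(A)\times\Aut(B)$ as a subgroup of $\Aut(F_n)$. For a basis element $x$ of $B$ and $w\in A$ define
\[\rho_x(w):x\mapsto xw,\qquad \lambda_x(w):x\mapsto w^{-1}x,\]
where all other basis elements are fixed. The maps $\rho_x,\lambda_x:A\to\Aut(F_n)$ are homomorphisms. Their images commute pairwise and are conjugate. They generate their direct product $\Tv(A)$.
\end{nota}

\begin{defi}
Let $g$ be an isometry of a metric space $Z$ and $\Sigma$ a finite family of isometries.
\begin{enumerate}[(i)]
\item We write $d_g(z):=d(z,gz)$ and call $|g|:=\inf d_g$ the \emph{translation length} of $g$.
\item We write $E_\Sigma(z):=\sum_{g\in\Sigma}d_g(z)^2$ and call $e_Z(\Sigma):=\inf E_\Sigma$ the \emph{energy} of $\Sigma$.
\item The group generated by $\Sigma$ has \emph{almost fixed points} if $e_Z(\Sigma)=0$.
\end{enumerate}
\end{defi}

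Property (iii) does not depend on the generators and passes to finitely generated subgroups. In a CAT(0) space the functions $d_g$ and $E_\Sigma$ are convex. If the space is complete, the projection to a non-empty closed convex invariant subset is equivariant and $1$-Lipschitz. Hence energies can be computed in any such subset.

Following Kleiner \cite{Kl99}, the \emph{dimension} of a complete CAT(0) space is the supremum of the topological dimensions of its compact subsets. It is subadditive for products, and $\dim(Z\times\R)=\dim Z+1$.

\begin{thm}[{\cite[Theorem 1.3 and Section 2.1]{CL10}}]\label{thm:dim}
A complete CAT(0) space has dimension at most $m\geq1$ if and only if every bounded subset $S$ has circumradius at most $\sqrt{m/(2m+2)}\,\diam S$. An ultralimit of such spaces has dimension at most $m$.
\end{thm}

\begin{thm}[Monod, Caprace--Lytchak]\label{thm:split}
Let $G_1\times G_2$ act by isometries on a complete finite dimensional CAT(0) space $Z$ without a fixed point in $Z\cup\partial Z$. Then there is a non-empty closed convex invariant subset which is equivariantly isometric to a product $Z_1\times Z_2$, where $G_i$ acts only on $Z_i$.
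\end{thm}

Indeed the action is non-evanescent by \cite[Proposition 1.8(i)]{CL10}, and this is the hypothesis of the splitting theorem \cite[Theorem 9]{Mo06}.

We also need the spine of the based version of Outer Space.

\begin{defi}
Let $B$ be free of rank $l\geq2$. The poset $K(B)$ consists of the isomorphism classes of finite connected based graphs $(G,v)$ with an isomorphism $\pi_1(G,v)\cong B$. We require that no edge separates and that all vertices except possibly $v$ have valency at least $3$. We write $G\geq G'$ if $G'$ arises from $G$ by collapsing a forest.

Let $H(G)$ be the set of half-edges at $v$. The \emph{degree} of $G$ is $2l-|H(G)|$, and $K_j(B)$ denotes the set of graphs of degree at most $j$. We use the same symbols for the geometric realisations.
\end{defi}

The group $\Aut(B)$ acts cocompactly on $K(B)$ with finite stabilizers.

\begin{thm}[Degree theorem, Hatcher--Vogtmann \cite{HV98}]\label{thm:degree}
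The complex $K_j(B)$ is $(j-1)$-connected for all $j\geq0$, and $K(B)$ is contractible.
\end{thm}

It makes no difference here whether separating edges are allowed, since collapsing them is a deformation retraction which does not raise the degree. It follows that $\Aut(B)$ is of type $FP_\infty$.

Finally let $\Delta_n$ be the \emph{Tits building} of $\Q^n=H_1(F_n)$, whose simplices are the flags of non-zero proper subspaces. The group $\Aut(F_n)$ acts on it via $\GL(n,\Z)$.

\begin{thm}[Solomon--Tits \cite{So69}]\label{thm:ST}
The reduced homology of $\Delta_n$ is concentrated in degree $n-2$. The \emph{Steinberg module} $\St:=\tilde H_{n-2}(\Delta_n)$ is free of rank one over the group of unipotent matrices in $\GL(n,\Q)$ which preserve a given complete flag.
\end{thm}

\section{Almost fixed points of transvections}
In this section $Z$ is a complete CAT(0) space. We will see that energy is additive for commuting actions. On the other hand the product of two commuting actions by transvections is conjugate to each of them, so all these energies are zero. We start with a standard observation.

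\begin{lem}\label{lem:commute}
Let $\Sigma_1,\dots,\Sigma_m$ be finite families of isometries of $Z$ such that members of different families commute. For every $\delta>0$ there is a point $z$ with $E_{\Sigma_i}(z)\leq e_Z(\Sigma_i)+\delta$ for all $i$.
\end{lem}

\begin{pf}
By induction the first $m-1$ inequalities define a non-empty set. It is closed, convex and invariant under $\Sigma_m$, so $e_Z(\Sigma_m)$ can be computed in it.
\end{pf}

The next lemma is a variant of the argument of Gersten \cite{Ge94}. Bridson \cite{Br11} proved it for semisimple actions, and for all actions if $n\geq6$.

\begin{lem}\label{lem:nielsen}
Let $n\geq4$ and let $\Aut(F_n)$ act by isometries on $Z$. For different basis elements $x,a$ the Nielsen automorphism $r_x:x\mapsto xa$ has translation length zero.
\end{lem}

\begin{pf}
For every isometry $g$ we have $|g^2|=2|g|$, since $g$ moves the midpoint of $[p,gp]$ by at most $\frac12d(p,g^2p)$. Now let $g$ and $h$ commute. In the quadrilateral $p,gp,ghp,hp$ the sum of the squares of the diagonals is at most the sum of the squares of the sides. By lemma \ref{lem:commute} this gives
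\[|gh|^2+|gh^{-1}|^2\leq2|g|^2+2|h|^2.\]
Applying this to the pair $gh,gh^{-1}$ gives the opposite inequality. So $q(g):=|g|^2$ satisfies the parallelogram law and is a quadratic form on every abelian group of isometries.

Choose two more basis elements $y,z$ and define $r_y,r_z$ with the same $a$. Then
\[q(r_xr_yr_z)=q(r_xr_y)+q(r_xr_z)+q(r_yr_z)-q(r_x)-q(r_y)-q(r_z).\]
All seven automorphisms in this formula are conjugate. For example $r_xr_yr_z$ fixes $yx^{-1}$ and $zx^{-1}$, so it is a Nielsen automorphism for the basis in which these replace $y$ and $z$. Hence $q(r_x)=3q(r_x)-3q(r_x)=0$.
\end{pf}

In the following proof we remove fixed points at infinity by passing to a transverse space of smaller dimension. This technique is due to Leeb \cite{Le00} and Caprace \cite{Ca09}.

\begin{prop}\label{prop:additive}
Let $\dim Z<\infty$, let $G$ be a group with finite generating set $S$, and let $\alpha,\beta$ be commuting isometric actions of $G$ on $Z$. Assume $|\alpha(s)|=|\beta(s)|=0$ for all $s\in S$. Then
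\[e_Z\big((\alpha(s)\beta(s))_{s\in S}\big)=e_Z\big((\alpha(s))_{s\in S}\big)+e_Z\big((\beta(s))_{s\in S}\big).\]
\end{prop}

\begin{pf}
We consider the action of $G\times G$ and use induction on $\dim Z$. If there is a fixed point in $Z$, for instance if $\dim Z=0$, all three terms vanish. If there is no fixed point in $Z\cup\partial Z$, we compute the terms in the product $Z_1\times Z_2$ of theorem \ref{thm:split}, where the formula is clear.

So assume that $\xi\in\partial Z$ is fixed. For $z\in Z$ let $c_z$ be the ray from $z$ to $\xi$. Fix $o\in Z$ and let $Z_\omega$ be an ultralimit of the pointed spaces $(Z,c_o(j))$, $j\in\N$. For $g\in G\times G$ the convex function $d_g\circ c_z$ is bounded and hence non-increasing. Thus $G\times G$ acts on $Z_\omega$. For every finite family $\Sigma$ in $G\times G$ we have
\[e_{Z_\omega}(\Sigma)=e_Z(\Sigma).\]
Here ``$\geq$'' holds in every ultralimit. For ``$\leq$'' note that $(c_z(j))_j$ defines a point of $Z_\omega$ at which $E_\Sigma$ is at most $E_\Sigma(z)$.

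The map $t\mapsto(c_o(j+t))_j$ is a geodesic line in $Z_\omega$ on which every $d_g$ is bounded. The union of all lines parallel to it is closed, convex and invariant, and it splits as $Z'\times\R$ by \cite[II.2.14]{BH99}. The group preserves the splitting and acts on $\R$ by translations. The generators $\alpha(s),\beta(s)$ still have translation length zero, so these translations are trivial. Hence $e_{Z'}(\Sigma)=e_Z(\Sigma)$ for all $\Sigma$. By theorem \ref{thm:dim} we have $\dim Z'<\dim Z$, and the induction hypothesis applies to $Z'$.
\end{pf}

\begin{thm}\label{thm:transvections}
Let $n\geq4$ and $F_n=A*B$, where $B$ has rank at least two. In every isometric action of $\Aut(F_n)$ on a complete finite dimensional CAT(0) space the group $\Tv(A)$ has almost fixed points.
\end{thm}

\begin{pf}
Let $S$ be the basis of $A$ and let $x,y$ be different basis elements of $B$. The automorphism $\theta:y\mapsto yx^{-1}$ satisfies
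\[\theta\rho_x(w)\theta^{-1}=\rho_x(w)\rho_y(w)\quad\text{for all }w\in A.\]
So the families $(\rho_x(s))_s$, $(\rho_y(s))_s$ and $(\rho_x(s)\rho_y(s))_s$ are conjugate and have the same energy $e$. Lemma \ref{lem:nielsen} and proposition \ref{prop:additive} give $e=2e$. Hence each of the commuting factors of $\Tv(A)$ has almost fixed points, and lemma \ref{lem:commute} finishes the proof.
\end{pf}

As in \cite{Br11} we pass to subgroups of finite index by inducing the action.

\begin{cor}\label{cor:virtual}
Let $A,B$ be as above and let a finite index subgroup $\Gamma\leq\Aut(F_n)$ act by isometries on $Z$, where $\dim Z<\infty$. Then every finitely generated subgroup of $\Gamma$ which is conjugate in $\Aut(F_n)$ to a subgroup of $\Tv(A)$ has almost fixed points.
\end{cor}

\begin{pf}
If $\Gamma$ has index $m$, the induced action of $\Aut(F_n)$ on $Z^m$ is isometric. The projection to the factor of the trivial coset is $\Gamma$-equivariant and $1$-Lipschitz. Now apply theorem \ref{thm:transvections} to $Z^m$.
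\end{pf}

\section{The twist complex}
The group $\Aut(B)$ does not normalize $\Tv(A)$. We therefore consider twists on all graphs in $K(B)$ at once.

\begin{nota}\label{not:setup}
Let $n\geq4$ and $F_n=A*B$ with ranks $k=\lfloor n/2\rfloor$ and $l=\lceil n/2\rceil$. Let $V,V'\subset\Q^n$ be the homology groups of $A$ and $B$. Fix a normal subgroup $\Gamma\leq\Aut(F_n)$ of finite index and set
\[N_A:=\Gamma\cap\Aut(A),\qquad N_B:=\Gamma\cap\Aut(B),\qquad N:=N_A\times N_B.\]
The group $N$ acts on $K:=K(B)$ via $N_B$ and on $K':=K(A)$ via $N_A$. Since $\Gamma$ is normal, $A_0:=\rho_x^{-1}(\Gamma)=\lambda_x^{-1}(\Gamma)$ does not depend on $x$ and is a characteristic subgroup of finite index in $A$.
\end{nota}

\begin{defi}
Let $(G,v)\in K$ and $w=(w_h)\in A^{H(G)}$. Attach a rose for $A$ at $v$ and insert the loop $w_h^{-1}$ at the beginning of each half-edge $h\in H(G)$. This defines an automorphism $\tau_G(w)$ which fixes $A$. If $b\in B$ is a loop which leaves $v$ through $h$, returns through $h'$ and does not meet $v$ in between, then
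\[\tau_G(w)(b)=w_h^{-1}\,b\,w_{h'}.\]
Such loops generate $B$, and $\tau_G$ is a homomorphism. The \emph{twist group} of $G$ is
\[U_G:=\tau_G\big(A_0^{H(G)}\big).\]
We denote by $T$ the group of automorphisms which fix $A$ and conjugate $B$ by an element of $A_0$. Exchanging $A$ and $B$ gives twist groups $U_G$ for $G\in K'$ and a group $T'$.
\end{defi}

\begin{lem}\label{lem:twists}
Let $G,G'\in K$ and $\nu\in N$.
\begin{enumerate}[(i)]
\item If $G\geq G'$, then $U_G\leq U_{G'}$, with equality if the degrees agree.
\item $U_G\cong A_0^{H(G)}$ is a subgroup of $\Gamma$ and is conjugate into $\Tv(A)$.
\item We have $T\leq U_G$, $\ \nu T\nu^{-1}=T$, $\ \nu U_G\nu^{-1}=U_{\nu G}$ and $U_G\cap N=1$.
\end{enumerate}
\end{lem}

\begin{pf}
(i): The preimage of the base point of $G'$ is a tree in $G$, and each $h'\in H(G')$ is attached to it. The path which runs from $v$ through this tree into $h'$ starts with a half-edge $\pi(h')\in H(G)$. The defining formula gives $\tau_G(w)=\tau_{G'}(w\circ\pi)$. The map $\pi$ is onto since $G$ has no leaves, so it is bijective if the degrees agree.

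(ii): For the standard rose the factors of $\tau_G$ are the $\lambda_x$ and $\rho_x$. The twist groups of the other roses are conjugate to this one under $\Aut(B)$. The general case follows by collapsing a maximal tree as in (i).

(iii): The group $T$ is the image of the constant tuples. The two conjugation formulas follow from the definitions. Elements of $U_G$ act trivially on $A$ and on the quotient $F_n\to B$, and in $N$ only the identity does so.
\end{pf}

We now apply the basic construction for complexes of groups, cf.\ \cite[II.12]{BH99}.

\begin{defi}
Let $C$ be the simplicial cone over $K\sqcup K'$. For a simplex $\sigma=(G_0>\dots>G_p)$ of $K$ or $K'$ set $U_\sigma:=U_{G_0}$. For a simplex containing the apex set $U_\sigma:=1$. The \emph{twist complex} is
\[W:=(\Gamma\times C)/\sim,\qquad (g\nu,p)\sim(g,\nu p),\qquad(gu,p)\sim(g,p),\]
where $\nu\in N$, the point $p$ lies in the open simplex $\sigma$, and $u\in U_\sigma$. Let $Y,Y'\subset W$ be the images of $\Gamma\times K$ and $\Gamma\times K'$.
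\end{defi}

By lemma \ref{lem:twists} the groups $U_\sigma$ are permuted by $N$ and can only grow when we pass to a face. So $W$ is a $\Gamma$-CW-complex with finitely many orbits of cells $g\sigma$. The stabilizer of $\sigma$ is $U_\sigma\rtimes N_\sigma$, where $N_\sigma$ is its stabilizer in $N$. All these groups are of type $FP_\infty$. Hence the equivariant cohomology $H^*_\Gamma(W;-)$ commutes with direct sums, by the spectral sequence of \cite[VII.7]{Bro82}.

The next lemma is the reason for requiring that both factors have rank at least two.

\begin{lem}\label{lem:vanishU}
For $G\in K$ and $i<|H(G)|$ we have $H^i(U_G;\St)=0$.
\end{lem}

\begin{pf}
The image $\bar U$ of $U_G$ in $\GL(n,\Z)$ acts trivially on $V$ and on $\Q^n/V$. By theorem \ref{thm:ST} the module $\St$ is free over $\Q\bar U$. Since $U_G$ is of type $FP_\infty$, it suffices to treat the coefficients $\Q\bar U$.

Partition $H(G)$ into blocks according to the components of $G\setminus\{v\}$. Each block has at least two elements because no edge separates. Let $L\cong\Z^k$ be the image of $A_0$ in the abelianization of $A$. The automorphism $\tau_G(w)$ acts trivially on homology if and only if the class of $w_h$ in $L$ is constant on each block. By the K\"unneth formula it is enough to show for $d\geq2$ that
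\[H^i\big(A_0^d;\Q[L^d/L]\big)=0\quad\text{for }i<d,\tag{$\star$}\]
where $L$ is embedded diagonally.

Let $t_1,\dots,t_r\in L$ be the images of a basis of $A_0$. The cohomology $H^*(A_0;\Q L)$ is concentrated in degree one, where it is
\[M=(\Q L)^r\big/\,\Q L\cdot(t_1-1,\dots,t_r-1).\]
The ring $\Q L$ is factorial, and the elements $t_i-1$ generate its augmentation ideal. As $k\geq2$ they have no common divisor except units. So $M$ is torsion free. Being finitely generated, it embeds in a free $\Q L$-module.

The first $d-1$ coordinates identify $L^d/L$ with $L^{d-1}$. Thus the cohomology of the subgroup $A_0^{d-1}$ with coefficients in $\Q[L^d/L]$ is concentrated in degree $d-1$. There it is the tensor product over $\Q$ of $d-1$ copies of $M$, which embeds in a free $\Q[L^{d-1}]$-module. The last factor $A_0$ acts on it through an infinite subgroup of $L^{d-1}$ and so has no non-zero invariants. The Hochschild--Serre spectral sequence now gives $(\star)$.
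\end{pf}

A graph of degree $j$ has $j$ fewer factors in its twist group than a rose. The degree theorem makes up for exactly this loss.

\begin{prop}\label{prop:vanishY}
We have $H^i_\Gamma(Y;\St)=0$ for $i<2l$ and $H^i_\Gamma(Y';\St)=0$ for $i<2k$. In particular both groups vanish for $i=n-2$.
\end{prop}

\begin{pf}
The two statements have the same proof. Let $K_j:=K_j(B)$ and let $Y_j$ be the image of $\Gamma\times K_j$, with $K_{-1}=Y_{-1}=\emptyset$. We show that $H^i_\Gamma(Y_j,Y_{j-1};\St)=0$ for $i<2l$ and all $j$.

Let $Q$ be a connected component of the subposet of graphs of degree exactly $j$, and let $N_Q$ be its stabilizer in $N$. By lemma \ref{lem:twists}(i) all $G\in Q$ have the same twist group $U_Q$. The simplices with $G_0\in Q$ span a subcomplex $C^Q$ of $C_*(K_j,K_{j-1})$, and the latter is the direct sum of the $C^Q$. So theorem \ref{thm:degree} gives
\[H_p(C^Q)=0\quad\text{for }p<j.\]
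The group $\Gamma_Q:=U_Q\rtimes N_Q$ acts on $C^Q$, with $U_Q$ acting trivially. By the definition of $W$, the complex $C_*(Y_j,Y_{j-1})$ is the direct sum of the induced complexes $\Q\Gamma\otimes_{\Q\Gamma_Q}C^Q$, one for each $N$-orbit of components. By Shapiro's lemma the contribution of $Q$ to $H^*_\Gamma(Y_j,Y_{j-1};\St)$ is the limit of a spectral sequence with terms
\[\Ext^q_{\Q\Gamma_Q}\big(H_p(C^Q),\St\big)=H^q\big(\Gamma_Q;\Hom_\Q(H_p(C^Q),\St)\big)\]
in total degree $p+q$. As a $U_Q$-module the coefficients on the right are a product of copies of $\St$. Since $U_Q$ is normal in $\Gamma_Q$, lemma \ref{lem:vanishU} shows that the term vanishes for $q<2l-j$. Hence every non-zero term has $p+q\geq2l$.
\end{pf}

\section{The Steinberg class}
The subcomplex $Y$ maps equivariantly to the orbit of the vertex $V\in\Delta_n$, and $Y'$ maps to the orbit of $V'$. We show that these maps cannot be joined over $W$, even on the level of chains.

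\begin{defi}
Let $\Lambda$ be a group with a homomorphism to $\GL(n,\Q)$ and let $P_*$ be a free $\Q\Lambda$-resolution of $\Q$. A \emph{section} over a $\Lambda$-CW-complex $E$ is a homotopy class of equivariant chain maps
\[P_*\otimes C_*(E)\to C_*(\Delta_n)\]
which preserve the augmentation. A \emph{section over $\Lambda$} is a section over the one-point complex.
\end{defi}

\begin{rem}\label{rem:sections}
The complex $P_*\otimes C_*(E)$ is free and computes $H_\Lambda^*(E;-)$. This has the following standard consequences.
\begin{enumerate}[(i)]
\item Sections can be pulled back along equivariant maps. If the map is an isomorphism on homology, the pullback is a bijection. Sections over an orbit $\Lambda/\Lambda'$ are the same as sections over the group $\Lambda'$.
\item Let $n\geq3$ and construct a section degree by degree. By theorem \ref{thm:ST} the only obstruction is a class
\[\varepsilon(E)\in H^{n-1}_\Lambda(E;\St),\]
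which we call the \emph{Steinberg class}. It is natural in $\Lambda$ and $E$, and it does not change if we use singular chains in $\Delta_n$.
\item In the same way there is at most one section if $n\geq3$ and $H_\Lambda^{n-2}(E;\St)=0$.
\end{enumerate}
\end{rem}

\begin{lem}\label{lem:base}
For $n=2,3$ there is no section over a finite index subgroup $\Lambda\leq\Aut(F_n)$.
\end{lem}

\begin{pf}
The building $\Delta_2$ is a discrete set without finite $\Lambda$-orbits, and a section would be a non-zero invariant $0$-chain.

Let $n=3$ and let $\bar\Lambda\leq\GL(3,\Z)$ be the image of $\Lambda$. It contains a group $\Lambda'\cong\Z^2$ of units of a totally real cubic field, acting on the ring of integers. The non-trivial elements of $\Lambda'$ have irreducible characteristic polynomials, so $\Lambda'$ acts freely on $\Delta_3$. Up to sign the Steinberg class is the image of $1\in H^0(\Lambda';\Q)$ under the two connecting maps of
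\[0\to\St\to C_1(\Delta_3)\to C_0(\Delta_3)\to\Q\to0.\]
Both maps are injective, since $H^0$ and $H^1$ of $\Z^2$ vanish on free modules. So the class is non-zero for $\Lambda'$ and hence for $\bar\Lambda$.

The kernel $J$ of $\Lambda\to\bar\Lambda$ is finitely generated, since the kernel of $\Aut(F_n)\to\GL(n,\Z)$ is \cite{Ma35}. The image of an equivariant homomorphism $J\to\St$ therefore spans a finite dimensional submodule. This submodule is zero, because $\St$ is free over an infinite cyclic subgroup of $\bar\Lambda$. By the five term exact sequence $H^2(\bar\Lambda;\St)\to H^2(\Lambda;\St)$ is injective, and the claim follows.
\end{pf}

\begin{thm}\label{thm:class}
\begin{enumerate}[(i)]
\item For $n\geq2$ there is no section over a finite index subgroup of $\Aut(F_n)$.
\item For $n\geq4$ and every $\Gamma$ as in notation \ref{not:setup} we have $\varepsilon(W)\neq0$.
\end{enumerate}
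\end{thm}

\begin{pf}
A section over a finite index subgroup restricts to a normal subgroup $\Gamma$ of finite index and then pulls back to $W$. So (ii) implies (i) in the same rank. By lemma \ref{lem:base} and induction it remains to deduce (ii) in rank $n$ from (i) in the ranks $k$ and $l$.

Assume that $s$ is a section over $W$. The vertices $V$ and $V'$ are fixed by $N$ and thus define sections $s_V,s_{V'}$ over $N$. We first show that $s_V=s_{V'}$. Since $C$ is contractible, the pullback of $s$ to $\Gamma\times_NC$ comes from a section $s_N$ over $\Gamma/N$. The groups $U_G$ with $G\in K$ fix $V$, so $(g,p)\mapsto gV$ is an equivariant map $Y\to\Delta_n$. By proposition \ref{prop:vanishY} and remark \ref{rem:sections}(iii) it induces the restriction of $s$ to $Y$. Hence $s_N$ and $s_V$ have the same pullback to $\Gamma\times_NK$. As $K$ is contractible we get $s_N=s_V$. The same argument with $Y'$ gives $s_N=s_{V'}$.

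Now we show that $s_V\neq s_{V'}$. Let $D^A$ be the augmented chain complex of the building of $V$, graded by the number of subspaces in a flag. So $D^A_0=\Q$ and $D^A_{j+1}=C_j(\Delta_k)$. Choose a free resolution $P^A$ of finite type for $N_A$. Its augmentation is a chain map
\[u_A:P^A\to D^A,\]
concentrated in degree zero. If $(h_j)$ were an equivariant null-homotopy of $u_A$, then $((-1)^jh_j)$ would be a section over $N_A$ in rank $k$. So by (i) the map $u_A$ is not null-homotopic. The same holds for the corresponding map $u_B:P^B\to D^B$ for $N_B$ and the building of $\Q^n/V$. Since the resolutions have finite type,
\[\Hom_N(P^A\otimes P^B,D^A\otimes D^B)\cong\Hom_{N_A}(P^A,D^A)\otimes\Hom_{N_B}(P^B,D^B)\]
as complexes. By the K\"unneth formula $u_A\otimes u_B$ is not null-homotopic.

Divide $C_*(\Delta_n)$ by the subcomplex spanned by the flags of which $V$ is not a member. Each remaining flag consists of $V$, a flag in $V$ and a flag in $\Q^n/V$. So the quotient is $N$-equivariantly isomorphic to $D^A\otimes D^B$. The quotient map sends $s_V$ to $u_A\otimes u_B$ and $s_{V'}$ to zero. Thus $s_V\neq s_{V'}$, which is a contradiction.
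\end{pf}

\section{CAT(0) metrics on reduced Outer Space}
The link between $\CVr$ and the building is the homology of short subgraphs. Flags of subgraphs were used to describe Outer Space at infinity in \cite{BF00} and \cite{BG20}.

\begin{defi}
Set $c:=1/(3n-3)$. For $X\in\CVr$ and $r>0$ let $V_r(X)\subseteq\Q^n$ be the first homology of the union of all edges shorter than $r$. The \emph{thin part} is the open invariant set
\[\mathcal T:=\{X\in\CVr\ |\ V_c(X)\neq0\}.\]
\end{defi}

The next lemma is the step at which we need $\CVr$ instead of $CV_n$.

\begin{lem}\label{lem:thinmap}
There is a continuous equivariant map $\mathcal T\to\Delta_n$.
\end{lem}

\begin{pf}
A longest edge of $X$ has length at least $c$. It does not separate, so some cycle runs through it. Hence $V_r(X)\neq\Q^n$ for $r\leq c$. For $X\in\mathcal T$ the set of $r\in(0,c)$ with $V_r(X)\neq0$ is an interval of positive length, and these subspaces form a flag. Push the normalized Lebesgue measure of the interval forward by $r\mapsto V_r(X)$. This gives the barycentric coordinates of a point of $\Delta_n$.

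The coordinates depend continuously on the edge lengths. This remains true when the lengths in a forest tend to zero, since collapsing a forest of edges shorter than $r$ does not change $V_r$. Equivariance is clear.
\end{pf}

For the next two lemmas let $n\geq4$ and let $\Gamma$ be as in notation \ref{not:setup}. Assume that $d$ is a $\Gamma$-invariant CAT(0) metric on $\CVr$ which induces the usual topology.

\begin{lem}\label{lem:thin}
If $g\in\Gamma$ has infinite order in $\Out(F_n)$, then $\{d_g<\delta\}\subseteq\mathcal T$ for some $\delta>0$.
\end{lem}

\begin{pf}
Otherwise there are $X_i\notin\mathcal T$ with $d_g(X_i)\to0$. These graphs have no circles shorter than $c$. After passing to a subsequence we find $\gamma_i\in\Gamma$ such that $\gamma_iX_i$ converges to a point $X$. Then $(\gamma_ig\gamma_i^{-1})\gamma_iX_i$ also converges to $X$. By proper discontinuity $\gamma_ig\gamma_i^{-1}$ fixes $X$ for large $i$, so it has finite order in $\Out(F_n)$.
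\end{pf}

\begin{lem}\label{lem:carrier}
There are finitely generated subgroups $O_\sigma\leq\Gamma$, one for each cell $\sigma$ of $W$, with the following properties.
\begin{enumerate}[(i)]
\item $O_{g\sigma}=gO_\sigma g^{-1}$ for $g\in\Gamma$, and $O_\sigma\leq O_{\sigma'}$ if $\sigma'$ is a face of $\sigma$.
\item $O_\sigma$ has almost fixed points in $(\CVr,d)$.
\item $O_\sigma$ contains an element of infinite order in $\Out(F_n)$.
\end{enumerate}
\end{lem}

\begin{pf}
For the simplices of $C$ set
\[O_\sigma:=\begin{cases}
U_\sigma&\text{if $\sigma$ lies in $K$ or $K'$,}\\
T&\text{if $\sigma$ is the cone over a simplex of $K$,}\\
T'&\text{if $\sigma$ is the cone over a simplex of $K'$,}\\
\langle T,T'\rangle&\text{if $\sigma$ is the apex.}
\end{cases}\]
By lemma \ref{lem:twists} this extends by conjugation to an assignment which satisfies (i).

The completion $Z$ of $(\CVr,d)$ is a CAT(0) space. It has finite dimension, see remark \ref{rem:completion} in the appendix. By corollary \ref{cor:virtual} and lemma \ref{lem:twists} the groups $U_\sigma$, $T$ and $T'$ have almost fixed points in $Z$. Up to inner automorphisms the elements of $T$ lie in $\Aut(A)$ and those of $T'$ lie in $\Aut(B)$. So they commute as isometries of $Z$, and $\langle T,T'\rangle$ has almost fixed points by lemma \ref{lem:commute}. Since $\CVr$ is dense in $Z$, we get (ii).

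Every $O_\sigma$ contains a conjugate of $T$ or $T'$. Let $a,a'$ be different basis elements of $A$ and $b$ a basis element of $B$. Conjugating $B$ by $a^m$ sends $a'b$ to the cyclically reduced word $a'a^{-m}ba^m$. For $m\neq0$ this automorphism is therefore not inner, and it lies in $T$ whenever $a^m\in A_0$. The same argument applies to $T'$ and gives (iii).
\end{pf}

Each cell of $W$ now has a shrinking family of convex sets in the thin part attached to it. We use these families as acyclic carriers.

\begin{thm}\label{thm:main}
Let $n\geq4$. No CAT(0) metric on $\CVr$ which induces the usual topology is invariant under a finite index subgroup of $\Out(F_n)$.
\end{thm}

\begin{pf}
Assume that $d$ is such a metric. It is invariant under a normal subgroup $\Gamma\leq\Aut(F_n)$ of finite index. We will show $\varepsilon(W)=0$, in contradiction to theorem \ref{thm:class}.

For a module $M$ let $M^\infty:=\prod_\N M/\bigoplus_\N M$ be the module of sequences up to finitely many terms. This is an exact functor, and the constant sequences give a natural map $M\to M^\infty$. Let $S_*$ denote singular chains. For a cell $\sigma$ of $W$ define $\mathcal G_\sigma\subseteq S_*(\mathcal T)^\infty$ as the subcomplex of all sequences $(c_i)$ such that for every $g\in O_\sigma$ the supremum of $d_g$ on the support of $c_i$ tends to zero. It suffices to require this for $g$ in a finite generating set $\Sigma$ of $O_\sigma$. By lemma \ref{lem:carrier}(i) we have $g\mathcal G_\sigma=\mathcal G_{g\sigma}$, and $\mathcal G_{\sigma'}\subseteq\mathcal G_\sigma$ for faces $\sigma'$ of $\sigma$.

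We claim that the augmented complex $\mathcal G_\sigma\to\Q^\infty\to0$ is exact. The sets $\{E_\Sigma<\delta\}$ are convex, and they are non-empty by lemma \ref{lem:carrier}(ii). So they are contractible. For small $\delta$ they lie in $\mathcal T$ by lemma \ref{lem:carrier}(iii) and lemma \ref{lem:thin}. Choosing points in these sets shows that the augmentation is onto. A reduced cycle in $\mathcal G_\sigma$ is represented by reduced cycles $c_i$ in sets $\{E_\Sigma<\delta_i\}\subseteq\mathcal T$ with $\delta_i\to0$. Each $c_i$ bounds a chain in the same set, which proves the claim.

The complex $P_*\otimes C_*(W)$ has a $\Q\Gamma$-basis of elements $f\otimes\sigma$, where $f$ runs through a basis of $P_*$ and $\sigma$ through the cells. By induction on the degree we obtain an equivariant chain map
\[\varphi:P_*\otimes C_*(W)\to S_*(\mathcal T)^\infty\quad\text{with}\quad\varphi(P_*\otimes\sigma)\subseteq\mathcal G_\sigma\]
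which lifts $\Q\to\Q^\infty$. Indeed $\varphi(\partial(f\otimes\sigma))$ is a reduced cycle in $\mathcal G_\sigma$, and we choose $\varphi(f\otimes\sigma)\in\mathcal G_\sigma$ with this boundary.

By lemma \ref{lem:thinmap} we get such a chain map into $S_*(\Delta_n)^\infty$ as well. The only reduced homology of this complex is $\St^\infty$ in degree $n-2$. By naturality the obstruction to the existence of such a map is the image of $\varepsilon(W)$ in $H^{n-1}_\Gamma(W;\St^\infty)$. So this image is zero.

Finally $H:=H^{n-1}_\Gamma(W;-)$ commutes with products and with direct sums. This gives an exact sequence
\[\bigoplus_\N H(\St)\to\prod_\N H(\St)\to H(\St^\infty).\]
The constant sequence $(\varepsilon(W),\varepsilon(W),\dots)$ maps to zero, so it has only finitely many non-zero terms. Hence $\varepsilon(W)=0$.
\end{pf}

\section{Filling loops in the Lipschitz metric}
For the Lipschitz metric two commuting twists give an explicit obstruction, which does not refer to a group action.

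\begin{defi}
\begin{enumerate}[(i)]
\item For $X,X'\in\CVr$ let $\Lambda(X,X')$ be the least Lipschitz constant of a map $X\to X'$ which respects the markings. The \emph{symmetric Lipschitz metric} of \cite{FM11} is
\[d_L(X,X'):=\log\Lambda(X,X')+\log\Lambda(X',X).\]
Both summands are non-negative.
\item An \emph{$R$-loop} in a metric space is a cyclic sequence of points with consecutive distances at most $R$. An \emph{$R$-filling} of it is a triangulated disc with a map of its vertices to the space, such that the boundary reads the loop and adjacent vertices have distance at most $R$.
\item The space has \emph{at least exponential Dehn function} if for some $R_0$ there are $R_0$-loops $\gamma_j$ with $O(j)$ points and the following property. For every $R$ there is a $c_R>0$ such that each $R$-filling of $\gamma_j$ has at least $c_R2^j$ triangles.
\end{enumerate}
\end{defi}

Let $n\geq4$ and $F_n=A*B$ with bases $a_1,\dots,a_k$ and $b_1,\dots,b_l$, where $k=\lfloor n/2\rfloor$. In this section we set $\alpha:=a_1^2\cdots a_k^2$ and $\beta:=b_1^2\cdots b_l^2$.

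\begin{lem}\label{lem:notboth}
For all $X\in\CVr$ we have $\max\{l_X(\alpha),l_X(\beta)\}\geq1/(3n)$.
\end{lem}

\begin{pf}
Otherwise both loops avoid a longest edge $e$ of $X$. Then $\alpha$ and $\beta$ fix vertices in the Bass--Serre tree of the free splitting given by $e$. The Whitehead graph of $\alpha$ is a circle, so $\alpha$ lies in no proper free factor of $A$ by the cut vertex lemma \cite{St99}. Hence all of $A$ fixes a vertex, and so does $B$. The signed number of crossings of $e$ is then a homomorphism $F_n\to\Z$ which vanishes on $A$ and on $B$. This is impossible, since $e$ does not separate.
\end{pf}

We measure twisting along an axis in the spirit of Clay and Pettet \cite{CP12}. Let $\tilde X$ be the universal cover of $X$. For $\xi\in\partial F_n\setminus\{\alpha^{\pm\infty}\}$ let $\pi_X(\xi)$ be the centre of the tripod spanned by $\xi$ and $\alpha^{\pm\infty}$. Define $t_\alpha(X)$ as the signed distance from $\pi_X(a_1^\infty)$ to $\pi_X(b_1^\infty)$ on the oriented axis of $\alpha$, divided by $l_X(\alpha)$. Exchanging $A$ and $B$ defines $t_\beta(X)$.

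\begin{lem}\label{lem:twistcoord}
If $d_L(X,X')\leq R$, then $|t_\alpha(X)-t_\alpha(X')|\leq1+3e^R/l_{X'}(\alpha)$. The same holds for $\beta$.
\end{lem}

\begin{pf}
Let $f:\tilde X\to\tilde X'$ be equivariant and $e^R$-Lipschitz. Since $X$ has total length $1$, bounded cancellation \cite[Lemma 3.1]{BFH97} says that $f$ maps each segment or line into the $e^R$-neighbourhood of the geodesic with the corresponding endpoints. Applied to the three sides of a tripod this gives $d(f\pi_X(\xi),\pi_{X'}(\xi))\leq e^R$.

Set $m:=\lfloor t_\alpha(X)\rfloor$. Then $\pi_X(b_1^\infty)$ lies between $\alpha^m\pi_X(a_1^\infty)$ and $\alpha^{m+1}\pi_X(a_1^\infty)$. So $\pi_{X'}(b_1^\infty)$ has distance at most $3e^R$ from the segment between $\alpha^m\pi_{X'}(a_1^\infty)$ and $\alpha^{m+1}\pi_{X'}(a_1^\infty)$.
\end{pf}

\begin{thm}\label{thm:dehn}
For $n\geq4$ the space $(\CVr,d_L)$ has at least exponential Dehn function. In particular it is not quasi-isometric to a CAT(0) space.
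\end{thm}

\begin{pf}
Let $X(p,q;s,t)$ be the rose with petals $\alpha^pa_i\alpha^{-p}$ of length $s$ and petals $\beta^qb_i\beta^{-q}$ of length $t$, rescaled to total length $1$. The elements $\alpha$ and $\beta$ have the same expression in each of these bases. Thus $l_X(\alpha)/l_X(\beta)=ks/(lt)$ on these roses. Moreover $t_\alpha-p$ and $t_\beta-q$ are constant on them. For example $\pi_X(b_1^\infty)$ is the common vertex of the minimal subtrees of $A$ and $B$, and $a_1^\infty=\alpha^{-p}(\alpha^pa_1\alpha^{-p})^\infty$.

Let $j\geq1$ and $m=2^j$. For $q\in\{0,m\}$ we join $X(0,q;1,1)$ to $X(m,q;1,1)$ by an \emph{$\alpha$-side} with $2j+1$ steps. First halve $s$ in each of $j$ steps, then change $p$ from $0$ to $m$, and then double $s$ in each of $j$ steps. Up to an inner automorphism the middle step conjugates the petals of length $1$ by $\alpha^{\pm m}$, which at this moment has length $2k$ before rescaling. So all steps have distance at most $R_0:=2\log(1+4n)$. In the same way we join $X(p,0;1,1)$ to $X(p,m;1,1)$ by a \emph{$\beta$-side} for $p\in\{0,m\}$. The four sides form an $R_0$-loop $\gamma_j$ with $8j+4$ points and four corners.

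Consider an $R$-filling of $\gamma_j$. Colour a vertex $X$ red if $l_X(\alpha)/l_X(\beta)<k/l$, and blue otherwise. Call an edge \emph{mixed} if its ends have different colours. On the boundary exactly the inner points of the $\alpha$-sides are red. So there are four mixed boundary edges, and each contains a different corner. Every triangle has no or two mixed edges. Hence two of the four mixed boundary edges are joined by a strip of $r\geq1$ different triangles, glued along mixed edges.

By lemma \ref{lem:notboth} and $1/2\leq k/l\leq1$, the loop $\beta$ has length at least $1/(6n)$ at red vertices, and $\alpha$ has length at least $1/(6n)$ at blue vertices. At both ends of a mixed edge, both loops therefore have length at least $e^{-R}/(6n)$. By lemma \ref{lem:twistcoord} the functions $t_\alpha$ and $t_\beta$ change by at most $1+18ne^{2R}$ along a mixed edge. Between two different corners one of them changes by $m$. This gives
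\[2^j\leq(r+1)(1+18ne^{2R}),\]
which is the first claim.

In a CAT(0) space, coning off along geodesics fills an $R_0$-loop with a number of triangles that is quadratic in its number of points. Up to a change of the constants this is preserved by quasi-isometries, and the second claim follows.
\end{pf}

\section{Appendix}
\begin{rem}[Dimension of the completion]\label{rem:completion}
Let $d$ be a CAT(0) metric on $\CVr$ which induces the usual topology. Its completion $Z$ is CAT(0) by \cite[II.3.11]{BH99}. We check that $\dim Z\leq m:=3n-3$, following the argument of \cite[Section 3.1]{CL10}.

Suppose that $r$ open convex subsets of $\CVr$ have empty intersection, while any $r-1$ of them have a common point. Non-empty convex sets are contractible, so by the nerve theorem the union is homotopy equivalent to $S^{r-2}$. An open subset of a polyhedron of dimension $3n-4$ has no homology above this degree. Hence $r\leq m+1$. Thus a finite family of open convex subsets of $\CVr$ has a common point as soon as any $m+1$ of its members have one.

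Let $S\subset\CVr$ be finite and $\rho>\sqrt{m/(2m+2)}\,\diam S$. By Jung's inequality \cite[Theorem A]{LS97} any $m+1$ points of $S$ lie in an open ball of radius $\rho$ in $Z$. By density its centre can be chosen in $\CVr$. So any $m+1$ of the open $\rho$-balls in $\CVr$ around the points of $S$ meet, and therefore all of them meet.

By density the resulting bound on the circumradius holds for all finite subsets of $Z$. It extends to bounded subsets, because a family of closed balls in $Z$ has a common point if every finite subfamily has one. Theorem \ref{thm:dim} now gives $\dim Z\leq m$.
\end{rem}

\end{document}
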